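\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oV}{\overline{V}}
\newcommand{\oH}{\overline{H}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Curved flame fronts in random flows]{Effective speed of curved flame fronts in stationary ergodic planar flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a flame front carried by a random incompressible flow of the plane. The model is the curvature G-equation, with or without the physical cutoff. We prove that it homogenizes almost surely in every steady, bounded, Lipschitz, stationary ergodic flow whose mean is smaller than the laminar speed. The flow intensity and the Markstein length are arbitrary, and no mixing is assumed. Earlier results for general random flows concern the equation without curvature, which is convex. The equation treated here is neither convex nor coercive.
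\end{abstract}

\maketitle

\section{Introduction}

We study a flame front in a steady incompressible flow $V$ of $\R^2$. The burnt region is $\{u<0\}$, and its boundary moves with the normal velocity
\[
V_n=S(1-d\kappa)+V\cdot\nu ,
\]
where $\nu=Du/|Du|$, $\kappa=\operatorname{div}\nu$, and $d>0$ is the Markstein length. We take either $S(s)=\max\{s,0\}$, which forbids unburning, or $S(s)=s$. When the eddies and the Markstein length are of size $\eps$, this gives the curvature G-equation
\begin{equation}\label{Geq}
\begin{cases}
u^\eps_t+S\Big(1-\eps d\operatorname{div}\dfrac{Du^\eps}{|Du^\eps|}\Big)|Du^\eps|+V\Big(\dfrac x\eps\Big)\cdot Du^\eps=0, & x\in\R^2,\ t>0,\\[2ex]
u^\eps(x,0)=u_0(x), & x\in\R^2.
\end{cases}
\end{equation}
The survey \cite{XYR} describes the physical background. The first question about this model is whether the wrinkled front has an effective speed as $\eps\to0$.

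For $d=0$ the answer is positive for periodic flows \cite{CNS,XY}, and for stationary ergodic flows with small mean \cite{CS13}; see also \cite{NN} for planar flows. The proofs in the random case use the control formula and subadditivity. For $d>0$, Gao, Long, Xin and Yu \cite{GLXY} obtained an effective speed for the cellular flow, discussed other periodic planar flows, and raised the non-periodic case. In dimension three, with the cutoff, the effective speed can fail to exist even in periodic shear flows \cite{MMTXY}. The closest random results that we know concern the law $V_n=a(x)-\kappa$ with $\inf a>0$, and they assume a finite range of dependence \cite{AC,Feldman}.

Our purpose is to settle the planar stationary ergodic problem for $d>0$. Given $M>0$, let $\Omega$ be the set of divergence-free fields that are bounded by $M$ and $M$-Lipschitz. It is compact for local uniform convergence. We assume that the law $\PP$ of $V$ on $\Omega$ satisfies
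\begin{equation}\label{Hyp}
\begin{cases}
\PP\text{ is invariant and ergodic under the translations }V\mapsto V(y+\cdot),\\
\oV:=\mathbb E[V(0)]\text{ is such that }b:=1-|\oV|>0.
\end{cases}
\end{equation}
Flows with zero mean and arbitrary intensity are thus allowed.

\begin{definition}
Equation \eqref{Geq} \emph{homogenizes to} $\oH\in C(\R^2)$ if, for every bounded uniformly continuous $u_0$, its viscosity solution converges locally uniformly, as $\eps\to0$, to the bounded viscosity solution of
\begin{equation}\label{Eff}
u_t+\oH(Du)=0,\qquad u(\cdot,0)=u_0 .
\end{equation}
\end{definition}

\noindent The result of this paper is the following.

\begin{theorem}\label{mainthm}
Assume \eqref{Hyp} and let $d>0$. There is a deterministic, continuous and positively $1$-homogeneous $\oH$ such that \eqref{Geq} homogenizes to $\oH$ for $\PP$-almost every $V$. Moreover
\begin{equation}\label{Enh}
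\oH(p)\ge |p|+\oV\cdot p\quad\text{for all }p\in\R^2 .
\end{equation}
\end{theorem}

Taking $u_0=\arctan(p\cdot x)$ with $|p|=1$, we see that an initially flat front with normal $p$ has the asymptotic speed $\oH(p)$. We obtain no rate of convergence, and we do not treat unsteady flows.

There are two obstacles. The first is that the forcing $1+V\cdot\nu$ changes sign, so that parts of the front might be left behind. We follow the way in which Alibaud and Namah \cite{AN} deal with a degenerate kinetic. They integrate the equation of the front, so that the curvature disappears. They bound the integral of the forcing from below through a conservation law, and only then turn to pointwise bounds by a minimum principle. Our conservation law is incompressibility. The outcome is a Lipschitz bound at large scales for arrival times. For a positive forcing, bounds of this type were proved by other means in \cite{CM,Feldman}.

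The second obstacle is that nonconvex equations need not homogenize in stationary ergodic media \cite{Ziliotto}. We construct correctors as limits in law, as is done in \cite{CS17}. This only provides some of the directions. Across the missing ones we define $\oH$ by linear interpolation, an idea taken from one-dimensional particle systems \cite{BGRS}. We justify the interpolation by touching a solution with corners made of two correctors, and by showing that the contact points fill a positive area. Contact sets were brought into stochastic homogenization in \cite{CSW}, for uniformly elliptic equations.

Four key lemmas lead to Theorem \ref{mainthm}. They give the oscillation bound (Section \ref{sec2}), the correctors (Section \ref{sec3}), a comparison principle at large scales (Section \ref{sec4}) and the treatment of the missing directions (Section \ref{sec5}). They are combined in Section \ref{sec6}. Some deterministic tools are postponed to the appendices.

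\subsection*{Conventions}
Discs $B(y,r)$ are closed, and $\Lambda:=1+M$. For $q\ne0$ and $\tau=q^\perp/|q|$, set
\[
F(x,q,X):=V(x)\cdot q+S(|q|-d\,X\tau\cdot\tau).
\]
Let $F_0$ be this operator with $S(s)=s$. Then $F\ge F_0$ and $|F|\le\Lambda|q|+d|X|$. We write $F[m]\le c$ if $m$ is an upper semicontinuous viscosity subsolution of $F(x,Dm,D^2m)=c$, and $F[m]\ge c$ if it is a lower semicontinuous supersolution. Semicontinuous envelopes of $F$ are used at $q=0$. If $F[m]=1$, then $m(x)-t$ solves $U_t+F[U]=0$, so $m$ is an arrival time. We use the following standard facts \cite{CIL,Giga,GGIS}; see also \cite[Sec.~2.1]{GLXY}.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Sub- and supersolutions are stable under half-relaxed limits, also when $V$ varies in $\Omega$.
\item A nondecreasing upper (lower) semicontinuous function of a subsolution (supersolution) of $U_t+F[U]=0$ is again one. If $F[m]\le c$ with a constant $c\ge0$, then $\min\{m,s\}$ and $\max\{m,s\}$ satisfy the same inequality for all $s\in\R$. Both statements come from $F[\Theta(m)]=\Theta'(m)F[m]$ for $\Theta'>0$ and from (a).
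\item The comparison principle holds for \eqref{Geq} in bounded cylinders, and in $\R^2$ for uniformly continuous data. It holds for $v+F(x/\eps,Dv,\eps D^2v)=f$ in $\R^2$ when $f$ is uniformly continuous and $f-p\cdot x$, $v-p\cdot x$ are bounded. Perron's method gives continuous solutions of both problems in $\R^2$.
\end{enumerate}

\section{Oscillation bound for the arrival time}\label{sec2}

Let $\psi$ be the stream function defined by $V-\oV=D^\perp\psi$ and $\psi(0)=0$. A disc $B(y,r)$ is called \emph{calm} if
\[
r\ge1\quad\text{and}\quad 2\pi d+\osc_{B(y,3r)}\psi<\frac{br}2 .
\]
This condition is open with respect to $V$. Our first key lemma is deterministic. Set $N_0:=4+40\pi/b$.

\begin{lemma}[Oscillation bound]\label{lemOsc}
Let $B(y,r)$ be calm and $c>0$. Let $m$ be continuous, with $F[m]\le c$ near $B(y,3r)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\Gamma\subset B(y,2r)$ is compact, connected and of diameter at least $r$, then $\max_{B(y,r)}m\le\max_\Gamma m+N_0cr$.
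\item If also $F[m]\ge c_0$ for some $c_0>0$, then $\osc_{B(y,r)}m\le N_0cr$.
\end{enumerate}
\end{lemma}

It rests on the integrated form of the law of motion.

\begin{lemma}\label{lemInt}
Let $\phi$ be smooth near a disc $B$, with $F_0[\phi]\le g$ where $D\phi\neq0$. Let $t$ be a regular value of $\phi$ and of $\phi|_{\partial B}$. Then each component $\gamma$ of $\{\phi=t\}\cap B$ has a length $|\gamma|$ such that
\[
b|\gamma|\le|\gamma|+\int_\gamma\oV\cdot\nu\le2\pi d+\osc_B\psi+\int_\gamma\frac g{|D\phi|}.
\]
\end{lemma}

\begin{proof}
On $\gamma$ we have
\begin{equation}\label{law}
1+V\cdot\nu-d\kappa\le g/|D\phi| .
\end{equation}
If $\gamma$ is closed, then $\int_\gamma\kappa=\pm2\pi$. Otherwise $\gamma$ cuts $B$ in two pieces, and we apply the Gauss--Bonnet formula to the piece for which $\nu$ is the outer normal. The circular arc and the two exterior angles contribute positively, so $\int_\gamma\kappa\le2\pi$ again. Finally $(V-\oV)\cdot\nu$ is a tangential derivative of $\psi$, so its integral is at least $-\osc_B\psi$.
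\end{proof}

\begin{proof}[Proof of Lemma \ref{lemOsc}]
We may take $y=0$ and $c=1$. Put $B=B(0,3r)$. By Lemma \ref{lemSmooth} of Appendix \ref{appB}, it suffices to prove (i) for a smooth $\phi$ with $F_0[\phi]\le g$ where $D\phi\ne0$, for some $g\ge1$ with $\int_B(g-1)\le\pi d^2$. Since $d<r$, we have $\int_Bg<10\pi r^2$.

By the coarea formula and Sard's theorem, there is a value $t$ as in Lemma \ref{lemInt} with
\[
0<t-\max_\Gamma\phi<\frac{40\pi r}b\quad\text{and}\quad\int_{\{\phi=t\}\cap B}\frac g{|D\phi|}\le\frac{br}4 .
\]
All the components of this level set are therefore shorter than $3r/4$. Those meeting $B(0,9r/4)$ are closed curves.

Let $x\in B(0,r)$ with $\phi(x)>t$. A transversal path from $x$ to $\Gamma$ in $B(0,9r/4)$ crosses the level set an odd number of times. Hence one closed component separates $x$ from $\Gamma$. Its interior $D$ is too small to contain $\Gamma$, so $x\in D$.

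For $s\ge t$, let $E_s:=D\cap\{\phi>s\}$ and $I(s):=\int_{E_s}g\le|E_s|+\pi d^2$. Let $s\in(t,\phi(x))$ be regular. On each outermost component of $\partial E_s$ the normal $\nu$ points inwards, so that $\int\kappa=-2\pi$ and $\int V\cdot\nu=0$. By \eqref{law} and the isoperimetric inequality, for almost every such $s$,
\[
-I'(s)\ge\int_{\partial E_s}\frac g{|D\phi|}\ge2\pi d+2\sqrt{\pi|E_s|}\ge2\sqrt{\pi I(s)} .
\]
Thus $\phi(x)-t\le\sqrt{I(t)/\pi}<4r$, which gives (i).

In case (ii), $m$ has no local minimum, as one sees by testing with a constant. Let $x$ minimize $m$ over $B(0,r)$, and let $\delta>0$. The component of $\{m<m(x)+\delta\}\cap B(0,2r)$ that contains $x$ must then reach $\partial B(0,2r)$. We apply (i) to its closure and let $\delta\to0$.
\end{proof}

We record this bound in a form suited to random flows.

\begin{definition}
A locally bounded function $f$ is called
\begin{itemize}[leftmargin=*]
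\item \emph{$N$-tame} in a set if $\osc_{B(y,r)}f\le Nr$ for all calm discs contained in that set;
\item \emph{$(\eta,R)$-flat} at $y$ if $|f(z)-f(y)|\le\eta(|z-y|+R)$ for all $z\in\R^2$;
\item \emph{negligible} if $f(x)=o(|x|)$ at infinity and if, for every $\eta>0$ and all large $R$, it is $(\eta,R)$-flat on a measurable set $G$ of density at least $1-\eta$.
\end{itemize}
The last condition means that $\liminf_{L\to\infty}|G\cap LO|/|LO|\ge1-\eta$ for every disc or rectangle $O$, whatever its center.
\end{definition}

Sums of negligible functions are negligible. We always take $\eta\le b/100$ and $\eta R\ge1+d$. A direct computation then shows that, if $\psi$ is $(\eta,R)$-flat at $y$,
\begin{equation}\label{flatcalm}
B(z,r)\text{ is calm whenever }r\ge\tfrac{20}b\,\eta\,(|z-y|+R).
\end{equation}
In particular $B(y,r)$ is calm for all $r\ge R$. Let $\ell(y)$ be the infimum of the $R$ such that $B(y,r)$ is calm for all $r\geq R$. If $\psi(x)=o(|x|)$, then $\ell$ is locally bounded and $\ell(y)=o(|y|)$, by \eqref{flatcalm}. Any function that is $N$-tame in a large enough disc around $y$ satisfies
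\begin{equation}\label{coarse}
|f(z)-f(y)|\le N(|z-y|+\ell(y)).
\end{equation}

\section{Slopes of the correctors}\label{sec3}

\begin{definition}
Given $V$, a pair $(m,c)$ of continuous functions on $\R^2$ with $c>0$ is a \emph{scaling limit} if there are $L_n\to\infty$ and continuous $m_n,c_n$ with $F[m_n]=c_n$ in $\R^2$ such that, locally uniformly,
\[
m_n(L_nx)/L_n\to m(x),\qquad c_n(L_nx)\to c(x).
\]
\end{definition}

By Lemma \ref{lemOsc}, for each disc $O$ there is $N$ such that $m_n$ is $N$-tame in $L_nO$ for large $n$. The second key lemma states that $m_n$ looks like a corrector around most points.

\begin{lemma}[Correctors]\label{lemCor}
There are a deterministic compact set $K\subset\{1/\Lambda\le|p|\le N_0\}$ and an at most countable dense subset $K_0$ of $K$ such that the following holds for almost every $V$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $\psi$ is negligible.
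\item For each $p\in K_0$, there are $N_0$-tame functions $m_p^\pm$ on $\R^2$ such that $F[m_p^+]\le1\le F[m_p^-]$ and $m_p^\pm-p\cdot x$ are negligible.
\item For each scaling limit and each disc $O$, there is a subsequence with the following property. For every $\eta>0$, all large $r$ and then all large $n$, a proportion at least $1-\eta$ of the points $y\in L_nO$ satisfy, for some $P=P(y)\in K$,
\begin{equation}\label{localplane}
|m_n(z)-m_n(y)-c(y/L_n)P\cdot(z-y)|\le\eta r\quad\text{for all }z\in B(y,r).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use the ergodic theorem in the following form \cite[Sec.~7.1]{JKO}: if $f$ is a bounded stationary field, then almost surely $f(L\,\cdot)$ converges weakly-$*$, as $L\to\infty$, to the conditional expectation of $f(0)$ given the invariant events.

Applied to $D\psi$, it gives $\psi(x)=o(|x|)$. The probability that $\psi$ is $(\eta,R)$-flat at $0$ thus tends to $1$ as $R\to\infty$. A second application, to the indicators of these events for rational $\eta,R$, gives (i). Since $C(\Omega)$ is separable, we may also assume that, for every disc $O$,
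\begin{equation}\label{equid}
\text{the law of }V(y+\cdot),\text{ with }y\text{ uniform in }LO,\text{ tends to }\PP\text{ as }L\to\infty.
\end{equation}

Fix a smooth probability density $\chi$ supported in $B(0,1)$. Translations act continuously on the Polish space $\Omega\times\{\mu\in C(\R^2):\mu(0)=0\}$ by
\[
(V,\mu)\mapsto\big(V(y+\cdot),\,\mu(y+\cdot)-\mu(y)\big).
\]
Let $\mathcal S$ be the set of pairs $(V,\mu)$ for which there are $V_j\to V$ in $\Omega$ and $w_j\in C(\R^2)$ such that $\chi*w_j\to\mu$ locally uniformly and, for the flow $V_j$,
\[
1-1/j\le F[w_j]\le1+1/j\quad\text{in }\{|x|<j\}.
\]
This set is invariant, and it is closed by a diagonal argument.

Let $(V,\mu)\in\mathcal S$, with $V$ satisfying (i). A disc that is calm for $V$ is calm for $V_j$ when $j$ is large. By Lemma \ref{lemOsc}, the $w_j$ are locally bounded, and their upper and lower half-relaxed limits $m^\pm$ are $N_0$-tame. Moreover $F[m^+]\le1\le F[m^-]$ and
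\begin{equation}\label{skeleton}
|m^\pm(y)-\mu(y)|\le N_0\ell(y),\qquad|\mu(z)-\mu(y)|\le N_0(|z-y|+\ell(y)+1).
\end{equation}
By \eqref{flatcalm}, $m^\pm-\mu$ are negligible.

We call \emph{state} an invariant probability measure $\QQ$ on $\mathcal S$ with first marginal $\PP$.

\begin{claim}\label{claimSlope}
Under any state there is almost surely a vector $P$, with $|P|\le N_0$, such that $\mu-P\cdot x$ is negligible.
\end{claim}

\noindent To see this, set $\tilde\mu(y):=\inf_z\{\mu(z)+N_0|y-z|\}$. This function is $N_0$-Lipschitz, and $0\le\mu-\tilde\mu\le N_0(\ell+1)$ by \eqref{skeleton}. The field $D(\chi*\tilde\mu)$ is bounded and stationary. The ergodic theorem gives $P$ such that $\tilde\mu-P\cdot x$, and hence $\mu-P\cdot x$, is $o(|x|)$. The conditional probability that $\mu-P\cdot x$ is $(\eta,R)$-flat at $0$, given the invariant events, therefore increases to $1$ with $R$. Another application of the ergodic theorem yields the claim.

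\medskip

Let $K_1$ be the set of $p$ for which some state has $P=p$ almost surely. Let $K$ be its closure, and let $K_0\subset K_1$ be at most countable and dense. For $p\in K_0$, Claim \ref{claimSlope} and inner regularity provide, for almost every $V$, some $\mu$ with $(V,\mu)\in\mathcal S$ and $\mu-p\cdot x$ negligible. This proves (ii). Rescaling $F[m_p^-]\ge1$ and using $F\le\Lambda|q|+d|X|$, we get $\Lambda|p|\ge1$.

\begin{claim}\label{claimK}
Under any state, $P\in K$ almost surely.
\end{claim}

\noindent The variable $P$ is translation invariant. For a Borel set $A$, the measure $\QQ(V\in\cdot\,,P\in A)$ is thus invariant, and it is dominated by $\PP$. By ergodicity it is a multiple of $\PP$, so $P$ and $V$ are independent. For almost every value $p$, the conditional law given $P=p$ then has first marginal $\PP$. It is invariant under rational translations, hence under all translations by continuity. It is therefore a state, and $p\in K_1$.

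\medskip

We turn to (iii). Let $\QQ_n$ be the law of
\[
\Big(V(y+\cdot),\ \frac{\chi*m_n(y+\cdot)-\chi*m_n(y)}{c(y/L_n)}\Big),\qquad y\text{ uniform in }L_nO .
\]
If $B(y,r)$ is calm and $n$ is large, the second component is $Cr$-Lipschitz in $B(0,r-1)$. By (i), $(\QQ_n)$ is tight. Let $\QQ$ be the limit of a subsequence. It is invariant, because $c$ is uniformly continuous and positive near $O$. Its first marginal is $\PP$ by \eqref{equid}, and it is carried by $\mathcal S$ by Skorokhod's representation theorem. So $\QQ$ is a state.

Given $\eta'>0$, consider the pairs $(V,\mu)$ such that all discs $B(z,\eta'r)$ with $|z|\le r$ are calm, and $\max_{|z|\le r}|\mu(z)-P\cdot z|<\eta'r$ for some $P\in K$. They form an open set. By Claims \ref{claimSlope} and \ref{claimK}, its $\QQ$-measure tends to $1$ as $r\to\infty$. For large $r$ and then large $n$, its $\QQ_n$-measure thus exceeds $1-\eta$. At the corresponding points $y$, tameness gives $|m_n-\chi*m_n|\le C\eta'r$ in $B(y,r)$. This implies \eqref{localplane} if $\eta'$ is small.
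\end{proof}

From now on we fix a flow $V$ satisfying (i)--(iii).

\section{A comparison result at large scales}\label{sec4}

The third key lemma shows that nearly parallel fronts have nearly equal speeds. We have no uniform modulus of continuity at the scale of the flow. We therefore make the fronts touch at a place where $\psi$ is flat.

\begin{lemma}[Comparison of parallel fronts]\label{lemPar}
Let $q\ne0$, $0<c<c'$ and $N>0$. There is $\delta>0$ for which the following situation cannot occur.

For some $L_n\to\infty$ and some disc $O$ centered at $x_0$, the functions $u_n,v_n$ are $N$-tame in $L_nO$ and satisfy $F[u_n]\le c$ and $F[v_n]\ge c'$ there. The functions $u_n(L_n\cdot)/L_n$ and $v_n(L_n\cdot)/L_n$ converge uniformly on $O$ to $u_\infty$ and $v_\infty$, and on $O$
\[
u_\infty(x)-u_\infty(x_0)-\delta|x-x_0|\le q\cdot(x-x_0)\le v_\infty(x)-v_\infty(x_0)+\delta|x-x_0| .
\]
\end{lemma}

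\begin{proof}
Let $\lambda:=\sqrt{c'/c}>1$. The constants $C$ below depend only on $q,c,c',N,M,b,d$. We choose the parameters in the following order.
\begin{itemize}[leftmargin=*]
\item First, $\eta$ is small in terms of these constants.
\item Next, $T$ is so large that $\psi$ is $(\eta,T)$-flat on a set $G$ of density at least $1-\eta$. We put $\rho:=(4\Lambda+4d+2)T$.
\item Then $\theta$ is given by Lemma \ref{lemAvoid} of Appendix \ref{appA} for $\rho$, $T$ and $\delta_0=1$. We take $\theta\le c_*$, with $c_*$ as in \eqref{nondeg}.
\item Last, $\delta$ is so small that $\delta\rho/\theta$ is small in terms of the constants $C$.
\end{itemize}

Suppose that the situation occurs. Move the origin to $L_nx_0$, call $5L$ the radius of $L_nO$, and rotate the axes so that $q=|q|e_1$. Put
\[
u:=\frac{u_n-u_n(0)}c,\qquad v:=\frac{v_n-v_n(0)}{c\lambda},\qquad\alpha:=\frac{|q|}c .
\]
For large $n$ we have, on $Q:=[-3L,3L]^2$,
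\begin{equation}\label{planes}
F[u]\le1,\quad F[v]\ge\lambda,\quad u\le\alpha x_1+C\delta L,\quad v\ge\frac\alpha\lambda x_1-C\delta L .
\end{equation}
For $0\le k\le\delta L$ and $0\le\xi\le2L$, define
\[
s(k,\xi):=\min\{v(x):\ x\in Q,\ |x_2|\le\xi,\ u(x)+k\ge v(x)\},
\]
and choose a minimizer $x=x(k,\xi)$. The admissible set is compact and contains $0$. Hence $s\le0$, and \eqref{planes} gives
\begin{equation}\label{thin}
|x_1|\le C\delta L,\qquad-C\delta L\le s\le0 .
\end{equation}
In $Q\cap\{|x_2|\le\xi\}$ we have $\min\{u+k,s\}\le v$, with equality at the minimizer. By Lemma \ref{lemTouch} of Appendix \ref{appA}, the minimizer is not an interior point. Thus $|x_2|=\xi$.

Let $\mathcal H$ be the set of $(k,\xi)\in[0,\delta L]\times[0,L]$ such that $s(k,\xi+2\rho)>s(k,\xi)-\theta$. The function $s$ is nonincreasing in each variable. By \eqref{thin},
\[
\int_0^L\big(s(k,\xi)-s(k,\xi+2\rho)\big)\,d\xi\le C\rho\delta L .
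\]
Our choice of $\delta$ therefore gives $|\mathcal H|\ge\delta L^2/2$. For $(k,\xi)\in\mathcal H$ and $z\in B(x,2\rho)$,
\begin{equation}\label{slow}
v(z)\le s-\theta\quad\Longrightarrow\quad u(z)+k<v(z).
\end{equation}

\begin{claim}
For some $(k,\xi)\in\mathcal H$, the distance $\sigma(x):=\dist(x,G)$ is less than $T$.
\end{claim}

\noindent Suppose not. Since $G$ has positive density, $\sigma=o(L)$ uniformly on $Q$. By \eqref{flatcalm} and tameness, the oscillations of $u$ and $v$ on $B(x,3\sigma(x))$ are at most $C\sigma(x)$. By \eqref{nondeg}, some $z$ with $|z-x|=1$ has $v(z)\le s-\theta$. Then $(v-u)(x)\le k<(v-u)(z)$ by \eqref{slow}. Hence $(k,\xi)$ lies within $C\sigma(x)$ of
\[
\Psi(x):=\big((v-u)(x),\,|x_2|\big).
\]
The open discs with centers $x$ and radii $\sigma(x)$ miss $G$. By \eqref{thin}, they lie in a rectangle $[-C\delta L,C\delta L]\times[-2L,2L]$. For large $n$, Lemma \ref{lemCover} of Appendix \ref{appB} gives $\delta L^2/2\le C\eta\,\delta L^2$. This is false for our choice of $\eta$, and the claim follows.

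\medskip

Fix such a pair, and put $\tilde u:=u+k-s$ and $\tilde v:=(v-s)/\lambda$. Then $F[\tilde u]\le1\le F[\tilde v]$ and $\tilde u(x)\ge0=\tilde v(x)$. If $t\le-\theta$, $z\in B(x,2\rho)$ and $\tilde v(z)\le t$, then \eqref{slow} gives
\[
\tilde u(z)<\lambda t<t .
\]
So $\{\tilde u\ge t\}$ and $\{\tilde v\le t\}$ do not meet in $B(x,2\rho)$ for $t\le-\theta$. By \eqref{flatcalm}, for all $z\in B(x,2\rho)$,
\[
\osc_{B(z,1)}\tilde u\le C\eta T<(\lambda-1)T .
\]
For $t=-T$, these two sets are therefore at distance at least $1$. This contradicts Lemma \ref{lemAvoid}.
\end{proof}

\section{Directions without correctors}\label{sec5}

The last key lemma says that the slope of a scaling limit cannot depart from the segment joining two points of $K_0$, unless $K$ does so too. We denote by $D^+$ and $D^-$ the first-order super- and subdifferentials.

\begin{lemma}[Contact with corners]\label{lemGap}
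Let $(m,c)$ be a scaling limit, and let $p_1,p_2\in K_0$ be linearly independent. Let $q=c(x_0)(\alpha_1p_1+\alpha_2p_2)$ with $\alpha_i>0$, and put $\lambda:=\alpha_1+\alpha_2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $q\in D^+m(x_0)$ and $\lambda>1$, then $K$ contains a point $a_1p_1+a_2p_2$ with $a_i\ge0$ and $a_1+a_2\ge\lambda$.
\item If $q\in D^-m(x_0)$ and $\lambda<1$, then $K$ contains a point $a_1p_1+a_2p_2$ with $a_i\ge0$ and $a_1+a_2\le\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity we may assume $c(x_0)=1$. Let $(\zeta_1,\zeta_2)$ be the basis dual to $(p_1,p_2)$, and fix $\lambda'$ strictly between $1$ and $\lambda$. The constants $C$ below do not depend on the parameters introduced after this point.

Let $\delta>0$ be small. Choose $\rho_0\le1$ such that, on $B(x_0,2\rho_0)$, we have $|c-1|<\delta$ and the inequality defining $q\in D^\pm m(x_0)$ holds with an error $\delta|x-x_0|$. Move the origin to $L_nx_0$, put $L:=\rho_0L_n$, and subtract a constant so that $m_n(0)=0$. Define
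\[
w_i:=\lambda'\big(m^-_{p_i}-m^-_{p_i}(0)\big)\ \text{ in case (i)},\qquad
w_i:=\lambda'\big(m^+_{p_i}-m^+_{p_i}(0)\big)\ \text{ in case (ii)}.
\]
Then $w_i=\lambda'p_i\cdot x+o(L)$ on $B(0,2L)$.

Take in turn $\eta$ small compared with $\delta^2$, $R$ large, $r\ge R/\eta$ large, and $n$ large along the subsequence of Lemma \ref{lemCor}(iii). That lemma gives a set $G\subset B(0,L)$ with
\[
|B(0,L)\setminus G|\le C\eta L^2,
\]
at whose points \eqref{localplane} holds and the functions $\psi$ and $w_i-\lambda'p_i\cdot x$ are $(\eta,R)$-flat. For $x\in B(0,L/2)$ we have $\sigma(x):=\dist(x,G)\le C\sqrt\eta L$. If moreover $z\in B(0,2L)$, then
\begin{equation}\label{nearG}
\begin{gathered}
|w_i(z)-w_i(x)-\lambda'p_i\cdot(z-x)|\le C\eta\,(|z-x|+\sigma(x)+R),\\
|m_n(z)-m_n(x)|\le C(|z-x|+\sigma(x)+R).
\end{gathered}
\end{equation}
If $\sigma(x)<R$, then \eqref{localplane} gives $P\in K$ such that, for $|\zeta|\le1/2$,
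\begin{equation}\label{atG}
\begin{gathered}
|m_n(x+r\zeta)-m_n(x)-rP\cdot\zeta|\le C\delta r,\\
|w_i(x+r\zeta)-w_i(x)-\lambda'r\,p_i\cdot\zeta|\le C\delta r .
\end{gathered}
\end{equation}

\medskip

\textbf{First case:} $q\in D^+m(x_0)$ and $1<\lambda'<\lambda$.

\smallskip

\noindent For $h\in[0,\delta L]^2$, consider the corner $W:=\max\{w_1-h_1,w_2-h_2\}$. Let $x=x(h)$ minimize $W$ over the compact set $\{m_n\ge W\}\cap B(0,2L)$, which contains $0$. Then $s:=W(x)\le0$.

We first locate $x$. Put $y_i:=p_i\cdot x$, $\bar y:=\max_i y_i$ and $\alpha:=\min_i\alpha_i$. We have
\[
\lambda'\bar y-C\delta L\le s\le m_n(x)\le\lambda\bar y-\alpha|y_1-y_2|+C\delta L .
\]
Since $s\le0$, this gives $\bar y\le C\delta L$ and $\alpha|y_1-y_2|\le(\lambda-\lambda')\bar y+C\delta L$. Hence $|x|\le C\delta L\le L/2$.

By minimality, $m_n<W$ at all points of $B(0,2L)$ where $W<s$. In particular, in this disc,
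\begin{equation}\label{past}
\max_i\{w_i(z)-w_i(x)\}<0\quad\Longrightarrow\quad m_n(z)<s+\max_i\{w_i(z)-w_i(x)\}.
\end{equation}

\begin{claim}\label{claimEdge}
We have $|h_i-(w_i-m_n)(x)|\le C(\sigma(x)+R)$ for $i=1,2$.
\end{claim}

\noindent The function $\min\{m_n,s\}$ satisfies $F\le1+2\delta<\lambda'$ and touches $W$ from below at $x$. Since $F[w_i]\ge\lambda'$, Lemma \ref{lemTouch} shows that $W$ cannot coincide with a single $w_i-h_i$ near $x$. So $(w_1-h_1)-(w_2-h_2)$ takes both signs in $B(x,1)$. By \eqref{nearG},
\[
|w_i(x)-h_i-s|\le C(\sigma(x)+R),\qquad i=1,2 .
\]
Next, \eqref{nearG} shows that \eqref{past} applies to $z=x-(\sigma(x)+R)(\zeta_1+\zeta_2)$. Thus $m_n(z)<s\le m_n(x)$, and so $|m_n(x)-s|\le C(\sigma(x)+R)$. The claim follows.

\medskip

If $\sigma(x(h))\ge R$ for all $h$, then Lemma \ref{lemCover} applies to $\Psi:=(w_1-m_n,w_2-m_n)$, with the radii $\sigma(x)$. It gives
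\[
\delta^2L^2\le C|B(0,L)\setminus G|\le C\eta L^2,
\]
which is false. Hence \eqref{atG} holds at some $x=x(h)$.

We insert \eqref{atG} into \eqref{past}, and use $s\le m_n(x)$. We find that $P\cdot\zeta\le\lambda'\max_ip_i\cdot\zeta+C\delta$ whenever $|\zeta|\le1/2$ and $\max_ip_i\cdot\zeta<-C\delta$. Now let $\delta\to0$ and then $\lambda'\to\lambda$. Since $K$ is compact, we obtain $P\in K$ with
\[
P\cdot(t_1\zeta_1+t_2\zeta_2)\ge\lambda\min\{t_1,t_2\}\quad\text{for all }t_1,t_2>0 .
\]
The coordinates $a_i=P\cdot\zeta_i$ are thus nonnegative, and their sum is at least $\lambda$.

\medskip

\textbf{Second case:} $q\in D^-m(x_0)$ and $\lambda<\lambda'<1$.

\smallskip

\noindent For $h\in[0,\delta L]^2$, let now $W:=\min\{w_1+h_1,w_2+h_2\}$. Let $x=x(h)$ minimize $m_n$ over the compact set $\{m_n\le W\}\cap B(0,2L)$, which contains $0$. Then $s:=m_n(x)\le0$. With $\underline y:=\min_iy_i$,
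\[
\lambda\underline y+\alpha|y_1-y_2|-C\delta L\le s\le W(x)\le\lambda'\underline y+C\delta L ,
\]
and again $|x|\le C\delta L\le L/2$.

By minimality, $\min\{W,s\}\le m_n$ in $B(0,2L)$, with equality at $x$. Since $F[w_i]\le\lambda'<1-2\delta\le F[m_n]$, Lemma \ref{lemTouch} shows that $(w_1+h_1)-(w_2+h_2)$ takes both signs in $B(x,1)$. As $m_n$ has no local minimum, some $z\in B(x,1)$ has $m_n(z)<s$. For this point $W(z)<s\le W(x)$. By \eqref{nearG},
\[
|h_i-(m_n-w_i)(x)|\le C(\sigma(x)+R),\qquad i=1,2 .
\]
Lemma \ref{lemCover} shows as before that \eqref{atG} holds at some $x=x(h)$. Since $W(x)\ge s$, we also have
\[
m_n(z)-m_n(x)\ge\min\{0,\ w_1(z)-w_1(x),\ w_2(z)-w_2(x)\}\quad\text{in }B(0,2L).
\]
In the limit we obtain $P\in K$ with $P\cdot\zeta\ge\lambda\min\{0,p_1\cdot\zeta,p_2\cdot\zeta\}$ for all $\zeta$. The choices $\zeta=\zeta_1$, $\zeta_2$ and $-\zeta_1-\zeta_2$ give (ii).
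\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec6}

\textbf{Step 1:} \emph{Existence of scaling limits.}

\smallskip

\noindent Let $p\ne0$. Let $f$ be uniformly continuous and such that, for some constant $k$,
\begin{equation}\label{smallf}
|f(x)-p\cdot x-k|\le\frac{|p|}{4N_0}\quad\text{in }\R^2 .
\end{equation}
Let $v^\eps$ be the solution of
\begin{equation}\label{disc}
v^\eps+F(x/\eps,Dv^\eps,\eps D^2v^\eps)=f\quad\text{in }\R^2
\end{equation}
with $v^\eps-p\cdot x$ bounded. By comparison with affine functions, this bound is uniform in $\eps$. The function $m(y)=v^\eps(\eps y)/\eps$ satisfies $F[m](y)=(f-v^\eps)(\eps y)$.

\begin{claim}\label{claimLim}
Every sequence $\eps\to0$ has a subsequence along which $v^\eps$ converges locally uniformly to a Lipschitz function $v$, and $(v,f-v)$ is a scaling limit.
\end{claim}

\noindent Suppose first that $f=p\cdot x$. Let $\overline w$ be the upper half-relaxed limit of $v^\eps-p\cdot x$, and let $\omega:=\sup\overline w$. Fix $\rho,\eta>0$, and choose $x_0$ with $\overline w(x_0)>\omega-\eta$. For small $\eps$ we have $v^\eps\le p\cdot x+\omega+\eta$ on $B(x_0,4\rho)$. On the segment $\Gamma=\{x_0-tp/|p|:\rho\le t\le2\rho\}$, this gives
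\[
v^\eps\le s:=p\cdot x_0-\rho|p|+\omega+\eta .
\]
At the points of $B(x_0,4\rho)$ where $v^\eps>s$, we have $f-v^\eps\le5\rho|p|-\omega$. So the rescaled version of $\max\{v^\eps,s\}$ satisfies $F\le c$ in this disc, for every $c>\max\{0,5\rho|p|-\omega\}$. The disc $B(x_0/\eps,\rho/\eps)$ is calm for small $\eps$, so Lemma \ref{lemOsc}(i) gives
\[
p\cdot x_0+\omega-\eta\le s+N_0c\rho .
\]
Letting $\eta\to0$, we get $|p|\le N_0c$. As $c$ and $\rho$ are arbitrary, $\omega\le-|p|/N_0$.

For a general $f$, comparison and \eqref{smallf} now give $f-v^\eps\ge|p|/(2N_0)-o(1)$ locally uniformly. Lemma \ref{lemOsc}(ii) then yields $\limsup_{\eps\to0}\osc_{B(x,\rho)}v^\eps\le C\rho$ for all $x$ and $\rho$. The claim follows by the diagonal argument of the Arzel\`a--Ascoli theorem.

\bigskip

\textbf{Step 2:} \emph{Definition of $\oH$.}

\begin{claim}\label{claimStar}
The set $K$ meets each ray from the origin at most once. It is not contained in any half-plane $\{P\cdot e\ge0\}$ with $|e|=1$.
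\end{claim}

\noindent Suppose that $p,tp\in K$ with $t>1$. Take $p',p''\in K_0$ close to $p$ and $tp$ respectively. Then $u_n=m^+_{p''}$ and $v_n=t\,m^-_{p'}$ contradict Lemma \ref{lemPar}, with $q=tp$, $c=1$, $c'=t$ and $N=tN_0$.

Suppose next that $P\cdot e\ge0$ for all $P\in K$. Claim \ref{claimLim} with $f=-e\cdot x$ provides a scaling limit $(m,c)$ such that $m+e\cdot x$ is bounded. Fix a disc $O$. Let $N$ be such that $m_n$ satisfies \eqref{coarse} on $L_nO$ for large $n$, and set
\[
\tilde m_n(y):=\min_{z\in L_nO}\{m_n(z)+N|y-z|\}.
\]
This function is $N$-Lipschitz, and $0\le m_n-\tilde m_n\le N\ell$ on $L_nO$. Hence $D\tilde m_n(L_n\cdot)$ tends weakly-$*$ to $Dm$ in $O$. Fix $\eta>0$ and then a large $r$. By \eqref{localplane} and \eqref{flatcalm},
\[
\tilde m_n(y+re)-\tilde m_n(y)\ge-C\eta r
\]
for a proportion at least $1-C\eta$ of the points $y\in L_nO$, along a subsequence. At the other points this difference is at least $-Nr$. We average over $y$, let $n\to\infty$ and then $\eta\to0$, and get $\int_Oe\cdot Dm\ge0$. But the mean of $e\cdot Dm$ over large discs tends to $-1$. This contradiction proves the claim.

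\medskip

The directions of the points of $K$ thus form a nonempty closed subset of the circle. Each complementary arc is shorter than $\pi$, and we call the corresponding open sector a \emph{gap}. Set $\oH(tp):=t$ for $p\in K$ and $t\ge0$. In a gap bounded by the rays through $p_1,p_2\in K$, set
\[
\oH(\alpha_1p_1+\alpha_2p_2):=\alpha_1+\alpha_2 .
\]
This function is deterministic, positively $1$-homogeneous, and positive away from $0$.

It is also continuous. Indeed, it is linear on the closure of each gap. Moreover, points of $K$ whose directions tend to that of $p\in K$ must tend to $p$, by compactness and Claim \ref{claimStar}. The segments joining them then tend to $p$ as well.

\bigskip

\textbf{Step 3:} \emph{Every scaling limit satisfies $\oH(Dm)=c$ in the viscosity sense.}

\smallskip

\noindent Let $q\in D^+m(x_0)$, and suppose that $t:=\oH(q)>c(x_0)$.

If $q=tp$ with $p\in K$, take $u_n=m_n$ and $v_n=t\,m^-_{p'}$, with $p'\in K_0$ close to $p$. On a small disc around $x_0$, these functions contradict Lemma \ref{lemPar}.

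Otherwise $q$ lies in a gap, bounded by the rays through some $\bar p_1,\bar p_2\in K$. Apply Lemma \ref{lemGap}(i) with $p_i\in K_0$ tending to $\bar p_i$. In the limit we get a point $P\in K$ in the closure of the gap with $\oH(P)\ge t/c(x_0)>1$. This is absurd, since $\oH=1$ on $K$.

Now let $q\in D^-m(x_0)$. From $F\le\Lambda|q|+d|X|$ and stability, we get $\Lambda|q|\ge c(x_0)$, so $q\ne0$. Suppose that $t:=\oH(q)<c(x_0)$. If $q=tp$ with $p\in K$, then $u_n=t\,m^+_{p'}$ and $v_n=m_n$ contradict Lemma \ref{lemPar}. If $q$ lies in a gap, Lemma \ref{lemGap}(ii) gives $P\in K$ with $\oH(P)<1$, which is again absurd.

\bigskip

\textbf{Step 4:} \emph{Convergence of $u^\eps$.}

\smallskip

\noindent Let $p\ne0$, and let $\varphi$ be an affine function of slope $p$ plus a smooth compactly supported function of small $C^1$ norm. Then $f:=\varphi+\oH(D\varphi)$ satisfies \eqref{smallf}. By Step 3, every limit $v$ in Claim \ref{claimLim} solves $v+\oH(Dv)=f$, and $v-\varphi$ is bounded. Testing with $\varphi\pm\eta\sqrt{1+|x|^2}$ and letting $\eta\to0$, we find $v=\varphi$. Consequently, as $\eps\to0$,
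\begin{equation}\label{ptf}
v^\eps\to\varphi\quad\text{and}\quad f-v^\eps\to\oH(D\varphi)\quad\text{locally uniformly}.
\end{equation}
We use $v^\eps$ as a perturbed test function in the sense of \cite{Evans}.

Let $\overline u$ and $\underline u$ be the half-relaxed limits of the bounded family $u^\eps$. Both equal $u_0$ at $t=0$, by comparison with $\tilde u_0\pm Ct$ for mollifications $\tilde u_0$ of $u_0$. Suppose that a smooth function touches $\overline u$ from above at $(x_0,t_0)$, with $t_0>0$. Let $p$ be its gradient and $a$ its time derivative there. By stability $a\le\Lambda|p|$, so $a+\oH(p)\le0$ when $p=0$.

Assume that $p\ne0$ and $a+\oH(p)>0$. For large $A$, the function
\[
\overline u-p\cdot(x-x_0)-A|x-x_0|^2-\beta(t),\qquad\beta(t):=a(t-t_0)+A(t-t_0)^2,
\]
has a strict local maximum at $(x_0,t_0)$. Cutting off $A|x-x_0|^2$ outside a small disc, we obtain a function $\varphi$ as above that equals $p\cdot(x-x_0)+A|x-x_0|^2$ near $x_0$.

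By \eqref{disc} and \eqref{ptf}, for small $\eps$, the function $v^\eps(x)+\beta(t)$ is a supersolution of \eqref{Geq} in a fixed small cylinder around $(x_0,t_0)$. By comparison, the maximum of $u^\eps-v^\eps-\beta$ over the cylinder is attained on its parabolic boundary. Letting $\eps\to0$ contradicts the strictness of the maximum.

So $\overline u$ is a subsolution of \eqref{Eff}. Reversing the inequalities shows that $\underline u$ is a supersolution. The comparison principle holds for \eqref{Eff}, since $\oH$ is continuous and independent of $x$. Hence $\overline u=\underline u$, and \eqref{Geq} homogenizes to $\oH$.

\bigskip

\textbf{Step 5:} \emph{The lower bound \eqref{Enh}.}

\smallskip

\noindent Let $|p|=1$, $L=1/\eps$ and $B=B(0,L)$. We use \eqref{ptf} with $\varphi=p\cdot x$, and then Lemma \ref{lemSmooth}. This gives a smooth $\phi=p\cdot x+o(L)$ on $B$ with $F_0[\phi]\le g$ where $D\phi\ne0$, for some $g\ge0$ such that
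\[
\int_Bg\le(\oH(p)+o(1))\,|B| .
\]
Fix $\eta>0$, and let $|t|\le(1-\eta)L$ be a value as in Lemma \ref{lemInt}. The set $\{\phi=t\}$ lies within $o(L)$ of the chord $\{p\cdot x=t\}\cap B$, whose length we call $l_t$. Its algebraic intersection number with the diameter directed by $p$ is $1$. One of its components $\gamma$ therefore runs between the two ends of the chord, up to $o(L)$, with $\int_\gamma\nu=l_t\,p+o(L)$. By Lemma \ref{lemInt},
\[
(1+\oV\cdot p)\,l_t\le\int_{\{\phi=t\}\cap B}\frac g{|D\phi|}+o(L).
\]
We integrate in $t$, use the coarea formula, and divide by $|B|$. Letting $L\to\infty$ and then $\eta\to0$ gives $1+\oV\cdot p\le\oH(p)$. \qed

\appendix

\section{A local avoidance result}\label{appA}

We first note a nondegeneracy property. Let $c_*:=1/(4\Lambda+4d)$ and $r\le1$. If $F[v]\ge1$ near $B(x,r)$, then
\begin{equation}\label{nondeg}
v(z)\le v(x)-c_*r^2\quad\text{for some }z\in\partial B(x,r).
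\end{equation}
Indeed, an interior minimum of $v+c_*|\cdot-x|^2$ would give $1\le2c_*(\Lambda+d)=1/2$.

The next lemma is a version for our equation of Ilmanen's localized avoidance principle for mean curvature flow, which is presented in \cite{CCMS}.

\begin{lemma}\label{lemAvoid}
Let $\rho,T,\delta_0>0$ and $A:=2\Lambda\rho+2d+1$, with $AT\le\rho^2/2$. For all $\theta>0$ small in terms of $\rho,T,\delta_0,M,d$, the following holds. Suppose that $F[u]\le1\le F[v]$ near $B=B(0,2\rho)$ and that $u(0)\ge0\ge v(0)$. Put
\[
U_t:=\{u\ge t\}\cap B,\qquad W_t:=\{v\le t\}\cap B .
\]
If $\dist(U_{-T},W_{-T})\ge\delta_0$, then $U_t\cap W_t\ne\emptyset$ for some $t\in[-T,-\theta]$.
\end{lemma}

\begin{proof}
Suppose not. Then $x\ne y$ on the compact set
\[
Z:=\{(x,y,t):\ -T\le t\le-\theta,\ x\in U_t,\ y\in W_t\}.
\]
Let $\xi(x,t):=\rho^2-|x|^2-A(t+T)$. Let $\vartheta$ be smooth and nonincreasing, equal to $1$ for $t\le-2\theta$ and to $0$ for $t\ge-\theta$. Call $1/\eps$ the maximum over $Z$ of
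\[
\vartheta(t)\,e^{-M(t+T)}\,\frac{\max\{\xi(x,t),0\}^2}{|x-y|}.
\]
By \eqref{nondeg}, $Z$ contains a point $(0,y,-2\theta)$ with $|y|=\sqrt{2\theta/c_*}$. Since $\xi(0,t)\ge\rho^2/2$ for $t\le0$, we get $\eps\le C\sqrt\theta$.

Let $(x,y,t)$ be a maximum point. The ratio is at most $\rho^4/\delta_0$ at time $-T$. For small $\theta$ we thus have
\[
-T<t<-\theta,\qquad\xi>0,\qquad|x|<\rho,\qquad|x-y|\le\eps\rho^4<\rho .
\]
Near this point, the smooth function
\[
\Phi:=|x-y|-\beta(t)\,\xi(x,t)^2,\qquad\beta(t):=\eps\,\vartheta(t)\,e^{-M(t+T)},
\]
is nonnegative on $Z$, and it vanishes at the point. Hence
\[
\mathbf 1_{\{u(x)\ge t\}}-\mathbf 1_{\{v(y)>t\}}-\Phi(x,y,t)
\]
has a local maximum there. By fact (b), the two indicators are respectively a subsolution and a supersolution of $U_t+F[U]=0$.

Put $e:=(x-y)/|x-y|$ and $q:=D_x\Phi=e+4\beta\xi x$. The parabolic theorem of sums \cite[Thm.~8.3]{CIL} gives, for each $\alpha>0$, matrices $X,Y$ such that
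\[
\Phi_t\le F(y,e,Y)-F(x,q,X),\qquad
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le D^2\Phi+\alpha(D^2\Phi)^2 .
\]
We test the matrix inequality with $(\tau,e^\perp)$, where $\tau=q^\perp/|q|$. As $|q-e|\le4\beta\xi\rho<1$, we have $0\le1-\tau\cdot e^\perp\le|q-e|^2$. Using $|x-y|=\beta\xi^2$, we obtain
\begin{align*}
X\tau\cdot\tau-Ye^\perp\cdot e^\perp&\le\frac{(1-\tau\cdot e^\perp)^2}{|x-y|}+4\beta\xi+O(\alpha)\\
&\le256\rho^4\beta^3\xi^2+4\beta\xi+O(\alpha).
\end{align*}
On the other hand $\Phi_t\ge M|x-y|+2A\beta\xi$. Since $S$ is nondecreasing and $1$-Lipschitz, letting $\alpha\to0$ gives
\[
M|x-y|+2A\beta\xi\le M|x-y|+4\Lambda\rho\beta\xi+4d\beta\xi+256d\rho^4\beta^3\xi^2 .
\]
By the choice of $A$, this implies $2\le256d\rho^6\eps^2$, which is false for small $\theta$.
\end{proof}

\begin{lemma}\label{lemTouch}
If $F[u]\le c$ and $F[v]\ge c'$ in an open set, with constants $0<c<c'$, then $u-v$ has no local maximum there.
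\end{lemma}

\begin{proof}
Otherwise we may assume that $u(0)=v(0)=0$ and $u\le v$ on some $B(0,2\rho)$. For every $t<0$, the compact subsets $\{u/c\ge t\}$ and $\{v/c'\le t\}$ of this disc are disjoint. This contradicts Lemma \ref{lemAvoid}, applied to $u/c$ and $v/c'$ with a small $T$ and then a small $\delta_0$.
\end{proof}

\section{Two auxiliary lemmas}\label{appB}

\begin{lemma}\label{lemSmooth}
Let $c>0$, and let $m$ be continuous with $F[m]\le c$ near a disc $B$. There are smooth functions $\phi_j\to m$ uniformly on $B$, and functions $g_j\ge c$, such that $F_0[\phi_j]\le g_j$ in $B\cap\{D\phi_j\ne0\}$ and $\int_B(g_j-c)\to0$.
\end{lemma}

\begin{proof}
Let $m^\alpha(x):=\max_y\{m(y)-|x-y|^2/(2\alpha)\}$, where $y$ ranges over a disc slightly larger than $B$. Near $B$, this function is Lipschitz and semiconvex, and it tends uniformly to $m$ as $\alpha\to0$.

At a maximizer $y$, the uniform continuity of $m$ gives $|x-y|^2/\alpha\to0$ uniformly. Replacing $V(y)$ by $V(x)$ in the subsolution inequality costs at most $M|x-y|^2/\alpha$. Hence $F_0[m^\alpha]\le c+\omega_\alpha$ near $B$, with $\omega_\alpha\to0$.

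By Alexandrov's theorem, this inequality holds pointwise almost everywhere on $\{Dm^\alpha\ne0\}$. Almost everywhere on $\{Dm^\alpha=0\}$, the pointwise Hessian vanishes. Let $\phi$ run through the mollifications of $m^\alpha$. Their gradients and Hessians converge almost everywhere to those of $m^\alpha$. Put $g:=\max\{c,F_0[\phi]\}$ where $D\phi\ne0$, and $g:=c$ elsewhere. Then $\limsup g\le c+\omega_\alpha$ almost everywhere.

For fixed $\alpha$, the gradients $D\phi$ are bounded and $D^2\phi\ge-I/\alpha$. The functions $g$ are therefore uniformly bounded, and Fatou's lemma gives $\limsup\int_B(g-c)\le\omega_\alpha|B|$. A diagonal choice ends the proof.
\end{proof}

\begin{lemma}\label{lemCover}
Let $Z\subset\R^2$, and let $\sigma$ be a bounded positive function on $Z$. Let $\Psi:Z\to\R^2$ satisfy $|\Psi(x')-\Psi(x)|\le C\sigma(x)$ whenever $|x'-x|\le3\sigma(x)$. Suppose that each point of a measurable set $\mathcal H$ lies within $C\sigma(x)$ of $\Psi(x)$ for some $x\in Z$. Then
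\[
|\mathcal H|\le9C^2\,\Big|\bigcup_{x\in Z}\{z:|z-x|<\sigma(x)\}\Big| .
\]
\end{lemma}

\begin{proof}
Vitali's lemma selects disjoint discs $B(x_j,\sigma(x_j))$ such that every $B(x,\sigma(x))$ meets one of them with $\sigma(x)\le2\sigma(x_j)$. For this index, $|x-x_j|\le3\sigma(x_j)$. The discs $B(\Psi(x_j),3C\sigma(x_j))$ therefore cover $\mathcal H$.
\end{proof}

\end{document}
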